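\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{coro}[theor]{Corollary}
\newenvironment{pf}{{\it Proof.}}{\hfill $\square$\\}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Var}{\mathrm{Var}}

\title{\bf Harmonic measures and harmonic functions on continuous foliations of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
Let $\F$ be a codimension one foliation of a closed Riemannian manifold, with smooth leaves and merely continuous holonomy. We classify its harmonic measures. Each ergodic one is supported on a minimal set. Either it comes from a transverse invariant measure, or it is the only harmonic measure on that set and Brownian paths contract transversals exponentially. In particular, every minimal foliation of codimension one is uniquely ergodic. We also show that the continuous leafwise harmonic functions form a finite dimensional space modulo the leafwise constant ones, and that this quotient vanishes for $\mathbb{R}$-covered foliations. Compact leaves and transverse invariant measures are allowed throughout.
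\end{abstract}

\section{Introduction}

Let $M$ be a closed smooth manifold of dimension $n+1$, and let $\F$ be a transversely oriented codimension one foliation of $M$ with smooth leaves. By this we mean that in suitable smooth charts the plaques are graphs $z=u(x,t)$, where $u$ is strictly increasing in $t$, and $u$ and all its $x$-derivatives are continuous in $(x,t)$. The holonomy maps are therefore only homeomorphisms.

The leaves carry the restriction of a smooth symmetric $2$-tensor on $M$ which is positive definite on $T\F$. The main example is the metric induced by a Riemannian metric on $M$. Other examples are any smooth leafwise metric on a smooth foliation, and the metric lifted from the base of a foliated circle bundle with holonomy in $\mathrm{Homeo}_+(S^1)$. A compact manifold whose boundary consists of leaves is brought into this setting by attaching collars foliated as products and then doubling.

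The leafwise Laplacian $\Delta$ generates a Brownian motion along the leaves. Its stationary probability measures are the {\em harmonic measures} of Garnett \cite{Ga}. A harmonic measure is {\em totally invariant} if it is locally the product of leaf volume and a transverse invariant measure. Let $H(M,\F)$ be the space of continuous functions that are harmonic on leaves, and $H_0(M,\F)$ the subspace of those that are constant on leaves. The foliation has the {\em Liouville property} when the two spaces coincide \cite{FZ}.

The following results are the closest to ours.
\begin{enumerate}
\item Deroin and Kleptsyn \cite{DK} proved that, for a transversely $C^1$ foliation, a minimal set without transverse invariant measure supports a unique harmonic measure, and that Brownian paths in it contract transversals exponentially. When the whole foliation has no transverse invariant measure, they determined all harmonic measures and $H(M,\F)$. Their proof uses the derivative of the holonomy.

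\item For continuous holonomy, they obtained uniqueness on minimal sets and minimality of supports when a transverse foliation preserves $\Delta$, using an idea of Thurston \cite{Th}. Malicet \cite{Mal} proved exponential contraction and unique ergodicity theorems for independent random homeomorphisms of the circle. In both settings the same random path drives all points of a transversal.

\item Fenley, Feres and Parwani \cite{FFP} established the Liouville property for foliated circle and interval bundles over negatively curved manifolds. Matsumoto \cite{Mat} extended this to all foliations whose leafwise metric is preserved by a transverse foliation. See \cite{DKNP} for random walks on the line.

\item Some condition on the metric is necessary. Deroin and Vernicos \cite{DV} found a transversely continuous metric on the Hirsch foliation, which is minimal, with several harmonic measures.
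\end{enumerate}

It is asked in \cite{FFP} what happens in codimension one outside the scope of \cite{DK}: with compact leaves, with other transverse invariant measures, or with continuous holonomy. We treat the three cases together.

Call a minimal set {\em measured} if it supports a transverse invariant measure, and {\em unmeasured} otherwise. A leafwise path {\em contracts at rate $\alpha$} if some transversal containing its initial point in its interior can be transported by holonomy along the whole path, with length $O(e^{-\alpha t})$ at time $t$.

\begin{theor}\label{main}
For every $(M,\F)$ as above, the following hold.
\begin{enumerate}
\item The support of each ergodic harmonic measure is a minimal set.
\item On a measured minimal set, all harmonic measures are totally invariant.
\item An unmeasured minimal set $Z$ supports exactly one harmonic measure $m_Z$. For a suitable $\alpha>0$, let $\eta_Z(p)$ be the probability that the Brownian path from $p$ converges to $Z$, is equidistributed with respect to $m_Z$, and contracts at rate $\alpha$. Then $\eta_Z$ is lower semicontinuous on $M$ and equals $1$ on $Z$.
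\item From every starting point, almost every Brownian path either behaves as in part 3 for some $Z$, or has only totally invariant measures as limits of its empirical measures.
\end{enumerate}
\end{theor}

To our knowledge, part 1 is new even for $C^\infty$ foliations with compact leaves.

\begin{coro}\label{minimal}
If $\F$ is minimal, then it has exactly one harmonic measure. From every starting point, almost every Brownian path is equidistributed with respect to it.
\end{coro}

The main theorem of \cite{DK} now holds in codimension one without transverse differentiability. We write $D^t$ for the leafwise heat semigroup.

\begin{coro}\label{noinv}
Suppose that $\F$ has no transverse invariant measure. Then it has finitely many minimal sets $Z_1,\dots,Z_k$. The functions $\eta_{Z_j}$ are continuous, have sum $1$, and form a basis of $H(M,\F)$. For every continuous $f$, the functions $D^tf$ converge uniformly to $\sum_j m_{Z_j}(f)\,\eta_{Z_j}$ as $t\to\infty$.
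\end{coro}

Our second theorem describes leafwise harmonic functions in general. A {\em border leaf} of an open saturated set $U$ is a leaf outside $U$ which has $U$ immediately on one of its sides. Recall that $\F$ is {\em $\mathbb{R}$-covered}, or {\em $I$-covered}, if the leaf space of its lift to the universal cover is a line, or a compact interval.

\begin{theor}\label{functions}
Let $f\in H(M,\F)$, and let $U$ be a component of the union of the leaves on which $f$ is not constant. Then the maximum and the minimum of $f$ over $\overline U$ are attained on border leaves of $U$, and never on compact border leaves. Moreover:
\begin{enumerate}
\item $H(M,\F)/H_0(M,\F)$ is finite dimensional;
\item $\mathbb{R}$-covered and $I$-covered foliations have the Liouville property.
\end{enumerate}
\end{theor}

The last statement answers the two questions that close the introduction of \cite{FFP} for the metrics considered here. That paper also allows metrics which are only transversely continuous, and we make no claim about those.

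\vskip .15in
Here is an outline of the proofs.
\begin{itemize}
\item A harmonic measure gives a measure on transversals. Unless it is totally invariant, holonomy along typical paths contracts this measure exponentially. A maximal inequality turns this into geometric contraction (section \ref{sec:contraction}). We take the use of a maximal function from Malicet \cite{Mal}.

\item Leaves in codimension one are ordered, so two plaques that enclose a small volume are close in $C^2$. This lets us couple Brownian motions on different leaves (section \ref{sec:coupling}), by the feedback method of Hairer, Mattingly and Scheutzow \cite{HMS}.

\item It remains to understand what happens next to a border leaf. The Laplacians of two plaques differ, in a weak sense, by at most a constant times the volume between them. We use this to replace Brownian motion by a reversible chain whose conductances have small total variation along transversals (section \ref{sec:discrete}).

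\item Two estimates for this chain show that harmonic measures vanish next to border leaves (sections \ref{sec:noncompact} and \ref{sec:compact}). The estimate for compact leaves adapts the area computation for symmetric random walks in \cite{DKN,DKNP} to variable conductances. It also gives theorem \ref{functions}.
\end{itemize}

\section{Brownian motion and harmonic measures}\label{sec:background}

The leaves are complete and have uniformly bounded geometry. We write $X_t$ for leafwise Brownian motion, and $P^p$, $P^m$ for its law when started at a point $p$ or from a measure $m$. The letters $C$ and $c$ denote positive constants that may change from line to line. We use the following standard facts; see \cite{Ga,Ca} and chapter 2 of \cite{CC2}.

\begin{enumerate}
\item The operators $D^t$ preserve $C(M)$. Hence the probability of visiting a given open set is a lower semicontinuous function of the starting point. From any starting point, almost surely every limit of the empirical measures $\frac1t\int_0^t\delta_{X_s}\,ds$ is harmonic.

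\item Harmonic measures have saturated supports and decompose into ergodic ones. If $m$ is ergodic, saturated Borel sets have measure $0$ or $1$, and the time-one shift $\theta$ on paths is ergodic for $P^m$.

\item In a foliation box, a harmonic measure has the form $h(x,t)\,d\vol_t(x)\,d\nu_0(t)$, where $h(\cdot,t)$ is positive and harmonic on almost every plaque. Up to a constant factor, $h$ continues along every path in almost every leaf. The vector field $\nabla\log h$ is well defined and bounded. It vanishes almost everywhere exactly when the measure is totally invariant.

\item A leaf of positive harmonic measure is compact. Indeed, on a non-compact leaf an integrable positive harmonic function would tend to zero at infinity by the Harnack inequality, contradicting the maximum principle.
\end{enumerate}

Fix a smooth flow $\varphi_z$ positively transverse to $\F$. A {\em segment} is a non-trivial closed arc of a flow line, and the vertical fibers of all our boxes are segments. The expression $h\,d\nu_0$ defines a measure $\nu$ on segments which does not depend on the box. By the Harnack inequality, holonomy within a box distorts $\nu$ by a bounded factor. If $J$ is a segment through the initial point of a leafwise path $X$, we denote by $J_s$ the segment through $X_s$ obtained by sliding the endpoints of $J$ along their leaves.

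Choose finitely many boxes $V$, each relatively compact in a larger box and containing a smaller open box called its {\em core}, so that the cores cover $M$. Take $\delta_0>0$ so small that $V$ contains the $\delta_0$-neighborhood of every segment of length at most $\delta_0$ meeting its core. For such a segment $J$, let $\vol_V(J)$ be the volume of the union of the plaques of $V$ that meet $J$. If $J$ has a marked point, put
$$\rho(J)=\max_V \vol_V(J)^{1/(2n+2)},$$
the maximum being over the boxes whose core contains that point. The marked point of $J_s$ is $X_s$.

Suppose two plaques of such a box meet $J$ and are the graphs of $u\le v$. The function $w=v-u$ is non-negative and has uniformly bounded derivatives. So $(\sup w)^{n+1}\le C\int w$, and interpolation between $C^0$ and $C^4$ gives
\begin{equation}\label{holder}
\|v-u\|_{C^2}\le C\rho(J).
\end{equation}
In particular the length of $J$ is at most $C\rho(J)$.

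\section{Contraction of holonomy}\label{sec:contraction}

\begin{propo}\label{contraction}
Let $m$ be an ergodic harmonic measure which is not totally invariant. There is $\alpha>0$ such that $P^m$-almost every path has the following property. Given $\varepsilon>0$, every sufficiently short segment $J$ through $X_0$ can be transported along the whole path, and $\rho(J_s)\le\varepsilon e^{-\alpha s}$ for all $s\ge0$.
\end{propo}
\begin{pf}
No leaf has positive measure, since $m$ would then be the normalized volume of a compact leaf. So $\nu$ has no atoms. Put $\lambda=\int|\nabla\log h|^2dm>0$. As $\Delta\log h=-|\nabla\log h|^2$, It\^o's formula gives
$$E^m\big[\log h(X_1)-\log h(X_0)\big]=-\lambda.$$

We first contract the measure $\nu$. Fix a small leafwise radius. Let $N$ be one plus the number of successive displacements of that size made by the path during $[0,1]$. Bounded geometry implies that $N$ is integrable. As long as $J_s$ has length at most $\delta_0$, the Harnack inequality gives $|\log(\nu(J_s)/\nu(J))|\le CN$ for $s\le1$. For $\delta\le\delta_0$ define
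$$A_\delta=\sup_J\ \log\frac{\nu(J_1)}{\nu(J)},$$
where $J$ ranges over the segments through $X_0$ such that $J_s$ has length at most $\delta$ for all $s\in[0,1]$. Then $|A_\delta|\le CN$ almost surely.

The differentiation theorem for measures on the line shows that $A_\delta$ tends almost surely to $\log h(X_1)-\log h(X_0)$ as $\delta\to0$. (It applies on all the vertical fibers of a box at once, because the functions $\log h(\cdot,t)$ are uniformly Lipschitz.) So we can fix $\delta$ with $E^m[A_\delta]<-\lambda/2$. Apply the ergodic theorem to $A_\delta$ and to $N$. For almost every path we get a finite $C_1$ such that
\begin{equation}\label{nucontr}
\nu(J_s)\le C_1\,\nu(J)\,e^{-\lambda s/2},
\end{equation}
provided the transported segments have length at most $\delta$ up to time $s$.

Next we compare $\nu$ with volume. For a plaque of $V$, let $Q_V$ be the supremum of $\vol_V(I)/\nu(I)$ over the intervals $I$ of the central fiber of $V$ that meet the plaque. The maximal inequality on the line gives $m\{p\in V:Q_V(p)>a\}\le C/a$. Let $Q(p)$ be the maximum of $Q_V(p)$ over the boxes whose core contains $p$. A path that enters the core of $V$ stays in the same plaque of $V$ for a further unit of time with probability at least $c$. By the Markov property and stationarity,
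$$P^m\Big\{\sup_{s\le1}Q(X_s)>a\Big\}\le C\sum_V\int_0^2P^m\{X_s\in V,\ Q_V(X_s)>a\}\,ds\le \frac{C}{a}.$$
The Borel--Cantelli lemma gives, almost surely, $Q(X_s)\le C_2e^{\lambda s/4}$ for all $s$, with $C_2$ depending on the path. Under the proviso of (\ref{nucontr}) we conclude that
$$\rho(J_s)^{2n+2}\le C\,Q(X_s)\,\nu(J_s)\le CC_1C_2\,\nu(J)\,e^{-\lambda s/4}.$$
If $J$ is short, then $\nu(J)$ is small, and this bound keeps the length of $J_s$ below $\delta/2$. By continuity the proviso never fails. Take $\alpha=\lambda/(8n+8)$.
\end{pf}

\section{Brownian motion on nearby leaves}\label{sec:coupling}

Let $m$ and $\alpha$ be as in proposition \ref{contraction}. Call a path {\em regular} if it converges to the support of $m$, is equidistributed with respect to $m$, and contracts at rate $\alpha$. This event is shift invariant. Let $\eta(q)$ be its $P^q$-probability.

\begin{propo}\label{coupling}
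The function $\eta$ is lower semicontinuous. If the support of $m$ is minimal, then $\eta=1$ on it.
\end{propo}
\begin{pf}
Choose $p$ in the support of $m$ such that $P^p$-almost every path is regular and satisfies the conclusion of proposition \ref{contraction}. We first prove that $\eta(q)\to1$ as $q\to p$.

Embed $M$ in a Euclidean space. Leafwise Brownian motion solves an It\^o equation
$$dX=\sigma(X)\,dW+\xi(X)\,ds.$$
Here $\sigma$ is the square root of twice the leafwise cometric, viewed as a symmetric matrix with range $T\F$, and $\xi$ is the leafwise Laplacian of the embedding. Both are smooth functions of the $2$-jet of the plaque. Suppose that $y$ is near $x$ and that its plaque meets a segment $J$ marked at $x$. Then (\ref{holder}) gives
\begin{equation}\label{coef}
|\sigma(x)-\sigma(y)|+|\xi(x)-\xi(y)|\le C\big(|x-y|+\rho(J)\big).
\end{equation}
Let $\zeta(x,y)$ be the orthogonal projection of $x-y$ to $T_y\F$. The plaque of $y$ has bounded curvature and passes within $C\rho(J)$ of $x$. So there is a small $r_1>0$ such that
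\begin{equation}\label{feedback}
|\zeta(x,y)|^2\ge\tfrac12|x-y|^2-C\rho(J)^2\qquad\text{when }|x-y|\le r_1.
\end{equation}

Fix a small $\varepsilon>0$ and start $X$ at $p$. For a segment $J$ with $p$ in its interior, let $T_1$ be the first time that $\rho(J_s)>\varepsilon e^{-\alpha s}$. Choose $J$ so that $T_1=\infty$ with probability at least $1-\varepsilon$. Let $q$ be a point with $|q-p|\le\varepsilon$ whose plaque meets the interior of $J$. On the leaf of $q$, and with the same $W$, solve
$$dY=\sigma(Y)\,dW+\xi(Y)\,ds+\Lambda\,\zeta(X,Y)\,1_{\{s<T\}}\,ds,\qquad Y_0=q.$$
The time $T$ is the minimum of $T_1$ and the first time that $|X-Y|=r_1$. The coefficients are smooth on the product of the two leaves, so the solution exists. By continuity, the plaque of $Y_s$ meets $J_s$ for $s<T$.

Put $R=|X-Y|^2$. If the constant $\Lambda$ is large, then It\^o's formula, (\ref{coef}) and (\ref{feedback}) give, for $s<T$,
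$$dR\le\big(-R+C\varepsilon^2e^{-2\alpha s}\big)\,ds+d(\text{martingale}).$$
Here $\Lambda$ and $C$ do not depend on $\varepsilon$. It follows that
$$E\big[R_T1_{\{T<\infty\}}\big]+E\int_0^TR_s\,ds\le C\varepsilon^2.$$
So $T=\infty$ with probability at least $1-C\varepsilon$. On this event $R_s$ converges, by the supermartingale convergence theorem, and its limit is $0$ because $R$ is integrable in time. Then $Y$ is asymptotic to $X$, and by (\ref{holder}) it contracts at rate $\alpha$. Thus $Y$ is regular with probability at least $1-C\varepsilon$.

The added drift is tangent to the leaf, where $\sigma$ has a bounded inverse. By Girsanov's theorem, the relative entropy of the law of $Y$ with respect to $P^q$ is at most $CE\int_0^TR_s\,ds\le C\varepsilon^2$. By Pinsker's inequality these laws are within $C\varepsilon$ in total variation. Hence $\eta\ge1-C\varepsilon$ on the closure of some open neighborhood $O_\varepsilon$ of $p$.

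Let $\pi_\varepsilon(q)$ be the probability of visiting $O_\varepsilon$ from $q$. Regular paths visit $O_\varepsilon$, so the strong Markov property gives
$$(1-C\varepsilon)\,\pi_\varepsilon\le\eta\le\pi_\varepsilon.$$
Thus $\eta$ is a uniform limit of lower semicontinuous functions, and is lower semicontinuous.

If the support is minimal, each of its leaves meets $O_\varepsilon$. So $\eta$ is positive on the support, and has a positive minimum there. By L\'evy's zero-one law, $\eta(X_s)$ converges almost surely to the indicator of the set of regular paths. Therefore almost every path starting in the support is regular.
\end{pf}

\section{Border leaves and their collars}\label{sec:collars}

Let $U\neq M$ be a connected open saturated set. A leaf $L$ outside $U$ is a {\em lower} border leaf if $\varphi_z(x)\in U$ for $x\in L$ and all small $z>0$. {\em Upper} border leaves are defined with $z<0$. There are only finitely many border leaves (\cite{CC1}, section 5.2). A point of $U$ close to $M\setminus U$ is joined to a border leaf by a short segment whose interior lies in $U$. In particular, the border leaves are dense in $\partial U$.

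Since the flow can be reversed, it is enough to consider a lower border leaf $L$. Put
$$\tau(x)=\inf\{z>0:\varphi_z(x)\notin U\},\qquad x\in L.$$
The {\em collar} of height $\varepsilon$ is the set of points $\varphi_z(x)$ with $x\in L$ and $0<z<\min(\varepsilon,\tau(x))$. The pair $(x,z)$ is determined by the point, as one sees by flowing backwards until leaving $U$. So the corresponding region of $L\times(0,\varepsilon)$ has finite volume.

We pull $\F$ back to a neighborhood of $L\times\{0\}$ in $L\times\mathbb{R}$. Over balls of a fixed small radius, its plaques are graphs with uniformly bounded derivatives. They tend to $0$ in every $C^k$ norm, uniformly, as their height tends to $0$. If $\tau(x)\ge\varepsilon$, the collar of height $\varepsilon$ has volume at least $c\varepsilon^{n+1}$ over a ball about $x$. Consequently
\begin{equation}\label{thin}
\{x\in L:\tau(x)\ge\varepsilon\}\ \text{ is relatively compact in the leaf }L.
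\end{equation}

\section{Discretization}\label{sec:discrete}

We construct a reversible chain on a family of fibers of the collar. It is related to the discretizations in \cite{LS,BL}. We need to control how it depends on the leaf, so we start from an averaging operator of finite range and apply Nummelin's splitting \cite{Nu}. On each leaf define
$$K=c_{N,r}\int_{-r}^r(r^2-y^2)^N\cos\big(y\sqrt{-\Delta}\big)\,dy,$$
with the constant chosen so that $K1=1$.

\begin{lem}\label{kernel}
There are integers $k_0$ and $N$ such that the following hold for each sufficiently small $r$.
\begin{enumerate}
\item The kernel of $K$ is symmetric, uniformly bounded in $C^{k_0}$, and comparable to $(r^2-d^2)_+^{N-(n-1)/2}$, where $d$ is the leafwise distance.
\item If $h$ is harmonic on $B(x,2r)$, then $Kh(x)=h(x)$.
\item Let $u\le v$ be plaques of small height over a ball $B=B(x,10r)$ of $L$. Use the projection to regard their operators $K_u,K_v$ as acting on functions on $B$. For $f,f'$ supported in $B(x,3r)$,
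\begin{align*}
\Big|\int f'\,(K_v-K_u)f\,d\vol_L\Big|&\le C\|f\|_{C^{k_0}}\|f'\|_{C^{k_0}}\int_B(v-u),\\
\Big|\int f\,d\vol_v-\int f\,d\vol_u\Big|&\le C\|f\|_{C^1}\int_B(v-u).
\end{align*}
\end{enumerate}
\end{lem}
\begin{pf}
Part 2 follows from finite propagation speed, since $h$ is a stationary solution of the wave equation.

For part 3 put $w=v-u$. The coefficients of the Laplacian of a graph are smooth functions of its $2$-jet. Taylor's formula therefore gives
$$\Delta_v-\Delta_u=\sum_{|\beta|\le2}(\partial^\beta w)\,D_\beta,$$
where the $D_\beta$ are second order operators whose coefficients have uniformly bounded derivatives. Integrating by parts to remove the derivatives from $w$, we get
\begin{equation}\label{weak}
\Big|\int f_2\,(\Delta_v-\Delta_u)f_1\,d\vol_v\Big|\le C\|f_1\|_{C^4}\|f_2\|_{C^2}\int_Bw
\end{equation}
for $f_1,f_2$ with compact support in $B$. The same argument proves the estimate for the volume forms. Duhamel's formula expresses $\cos(y\sqrt{-\Delta_v})-\cos(y\sqrt{-\Delta_u})$ as
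$$\int_0^y\frac{\sin((y-y')\sqrt{-\Delta_v})}{\sqrt{-\Delta_v}}\,(\Delta_v-\Delta_u)\cos\big(y'\sqrt{-\Delta_u}\big)\,dy'.$$
Apply this to $f$, pair it with $f'\,d\vol_L$, and move the sine operator across by self-adjointness. We obtain integrals of the form (\ref{weak}), in which $f_1$ and $f_2$ are solutions of wave equations supported in $B(x,5r)$. Energy estimates and Sobolev embedding bound their $C^4$ norms by the $C^{k_0}$ norms of $f$ and $f'$, for some $k_0$ depending only on $n$. This proves part 3.

The spectral multiplier defining $K$ decays to order $N+1$. So for $N$ large, elliptic regularity bounds the kernel in $C^{k_0}$. For positivity we use the Hadamard parametrix (\cite{Be}; \cite{Ho}, section 17.4). For small $|y|$, the kernel of $\cos(y\sqrt{-\Delta})$ is
$$\sum_{j=0}^{j_0}a_j\,|y|\,\frac{(y^2-d^2)_+^{\,j-(n+1)/2}}{\Gamma(j-(n-1)/2)}+R.$$
The $a_j$ are smooth and $a_0$ is positive. For $j_0$ large, $R$ is bounded and vanishes when $d>|y|$. All bounds are uniform, by bounded geometry. Integrate against $(r^2-y^2)^N$. By the beta integral, the $j$th term becomes a constant times $a_j(r^2-d^2)_+^{N+j-(n-1)/2}$, with a positive constant for $j=0$. The remainder contributes $O(r(r^2-d^2)_+^N)$. For small $r$ the term $j=0$ dominates all the others.
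\end{pf}

Fix such an $r$ and a maximal $r/20$-separated set $\{x_i\}$ in $L$. Choose a partition of unity $\{\chi_i\}$ with uniformly bounded derivatives, such that $\chi_i$ is supported in $B(x_i,r/8)$ and is bounded below on $B(x_i,r/10)$. Call $i$ and $j$ {\em adjacent} if $d(x_i,x_j)\le2r$, and {\em close} if $d(x_i,x_j)\le r/8$. Adjacent indices $i,j$ are joined inside $B(x_i,3r)$ by at most $100$ steps between close indices. Any two indices are joined by a chain of such steps.

A {\em state} is a pair $s=(i,t)$. Its plaque $P_s$ is the one over $B(x_i,10r)$ through the point $(x_i,t)$. Two states on a common plaque are adjacent, or close, when their indices are. For a function $h$ on $P_s$ put
$$v(s)=\int_{P_s}\chi_i\,d\vol,\qquad \pi(s)=v(s)^2,\qquad \bar h(s)=\frac1{v(s)}\int_{P_s}\chi_ih\,d\vol .$$

Choose a small $\varepsilon$ and intervals $I_i=(0,\tau_i)$, possibly empty, with $\tau_i\le\min(\varepsilon,\tau(x_i))$. A state $(i,t)$ is {\em live} if $t\in I_i$, and {\em dead} otherwise. Let $\omega_i$ be the volume swept out by the plaques of the live states with index $i$, and put $\Omega=\sum_i\omega_i$. By section \ref{sec:collars}, $\Omega$ is finite. If $L$ is compact, then $\Omega\to0$ as $\varepsilon\to0$.

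A {\em word} of length $|\gamma|=\ell\ge1$ is a sequence $\gamma=(i_0,\dots,i_\ell)$ in which consecutive indices are adjacent. Its reversal is $\gamma^{-1}$. Starting from a live state $s=s_0$ with index $i_0$, holonomy gives states $s_1,s_2,\dots$ along the word. We say that $\gamma$ is {\em live at $s$} if $s_0,\dots,s_\ell$ are all live, and we then write $\gamma s=s_\ell$. We say that $\gamma$ {\em dies at $s$} if $s_\ell$ is the first dead state. The heights at which $\gamma$ is live form an initial interval $I_\gamma$ of $I_{i_0}$, and holonomy maps it increasingly onto $I_{\gamma^{-1}}$. A {\em short} word is one of the form $(i,i,j)$ with $i$ and $j$ close.

\begin{propo}\label{discrete}
For $\varepsilon$ small there are continuous functions $c_\gamma\ge0$ on $I_\gamma$, numbers $b_\gamma=b_{\gamma^{-1}}$, and a function $\kappa\ge0$ on the live states, with the properties below. The constants $c$, $C$ and $q<1$ do not depend on $\varepsilon$ or on the intervals $I_i$.
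\begin{enumerate}
\item $c_\gamma(s)=c_{\gamma^{-1}}(\gamma s)$, and $\pi(s)=\kappa(s)+\sum_{\gamma\text{ live at }s}c_\gamma(s)$.
\item If a short word $\gamma$ is live at $s$, then $c_\gamma(s)\ge c$. If it dies at $s$, then $\kappa(s)\ge c$.
\item $c_\gamma\le b_\gamma$ and $\kappa(s)\le\sum_{\gamma\text{ dies at }s}b_\gamma$. The sum of $b_\gamma$ over the words of length $\ell$ with a given first letter is at most $Cq^\ell$.
\item $\sum_\gamma|\gamma|^2\,\Var(c_\gamma)\le C\Omega$, where $\Var$ is total variation on $I_\gamma$.
\item Let $h$ be a positive harmonic function on $P_s$ which continues along all words that are live or die at $s$. Suppose that $h\ge h_0\ge0$ on the plaques of the dead states so reached. Then
$$\pi(s)\bar h(s)\ge\sum_{\gamma\text{ live at }s}c_\gamma(s)\,\bar h(\gamma s)+h_0\,\kappa(s).$$
\end{enumerate}
\end{propo}
\begin{pf}
On plaques of small height, define
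$$K'f=Kf-\theta_0\sum_j\chi_j\int\chi_jf\,d\vol.$$
By lemma \ref{kernel}, a small fixed $\theta_0>0$ makes the kernel of $K'$ non-negative. It is symmetric, and $K'1\le1-c$. Lemma \ref{kernel} also shows that these kernels converge uniformly to the one on $L$ as the height tends to $0$: they converge weakly and are bounded in $C^1$. So for small $\varepsilon$ all of them, written as densities with respect to $\vol_L$, are dominated by one symmetric kernel $\overline K$ on $L$ with $\overline K1\le q<1$. Put
$$a(i_1\dots i_k)=\int_L\chi_{i_k}\overline K\chi_{i_{k-1}}\cdots\overline K\chi_{i_1}\,d\vol_L,$$
and $a=1$ for the empty sequence. This is invariant under reversal. Its sum over all sequences of $k$ letters with a given first letter is at most $Cq^k$.

Given $s$ and a word $\gamma=(i_0,\dots,i_\ell)$, define the function
$$f_\gamma=\chi_{i_\ell}K'\chi_{i_{\ell-1}}\cdots\chi_{i_2}K'(\chi_{i_1}\chi_{i_0}),$$
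where each $K'$ acts on the plaque reached by holonomy at that stage. For $\ell=1$ this means $f_\gamma=\chi_{i_1}\chi_{i_0}$. Let $\gamma j$ be the word $\gamma$ followed by the letter $j$, and let $s'$ be its last state. Set
$$c_{\gamma j}(s)=\theta_0\,v(s)\,v(s')\int f_\gamma\,\chi_j\,d\vol,$$
and set $c_\gamma=0$ for words of length one. The symmetry of $K'$ gives the first identity in part 1. For a short word the integral is $\int\chi_i^2\chi_j$, which is bounded below.

Since $Kh=h$ and $K'f_\gamma=\sum_jf_{\gamma j}$, we have
$$v(s)\int f_\gamma h=\sum_j v(s)\int f_{\gamma j}h+\sum_jc_{\gamma j}(s)\,\bar h(s').$$
Start from $\pi(s)\bar h(s)=\sum_jv(s)\int f_{(i_0,j)}h$ and apply this identity repeatedly to live words. Set aside every term whose last state is dead. Define $\kappa(s)$ as the sum of the terms set aside when $h=1$. The terms still to be expanded after $\ell$ steps are non-negative, and for $h=1$ their sum is $O(q^\ell)$. This proves parts 1, 2 and 5.

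The kernel of $K'$ is bounded in $C^{k_0}$, so
\begin{equation}\label{smooth}
\|f_\gamma\|_{C^{k_0}}\le C\,a(i_1\dots i_{\ell-1}).
\end{equation}
Part 3 follows with $b_\gamma=C\,a(i_1\dots i_{\ell-1})$.

For part 4, compare $c_\gamma$ at two heights in $I_\gamma$ by changing one factor at a time. The factors are the operators $K'$, the volume form, and the two numbers $v$. Let $w_k\ge0$ be the difference of the two plaques at the letter $i_k$. When the operator following $i_k$ is changed, it is paired with two functions, formed from the parts of the word on either side. Both satisfy bounds of the form (\ref{smooth}). By part 3 of lemma \ref{kernel}, the change is at most
$$C\,a(i_1\dots i_{k-1})\,a(i_{k+2}\dots i_{\ell-1})\int w_k .$$
The remaining factors give terms of the same form with $k=0$ or $k=\ell$. Over any partition of $I_\gamma$, the integrals $\int w_k$ add up to at most $\omega_{i_k}$. Hence
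$$\Var(c_\gamma)\le C\sum_{k=0}^\ell a(i_1\dots i_{k-1})\,a(i_{k+2}\dots i_{\ell-1})\,\omega_{i_k}.$$
Sum first over the words of length $\ell$ with $i_k$ fixed. The total in part 4 is then at most $C\sum_i\omega_i\sum_\ell\ell^3q^\ell$.
\end{pf}

For a measure $\mu$ on the live states, let $\gamma^*\mu$ be its pull-back to $I_\gamma$ by holonomy along $\gamma$. If $\mu$ is finite and $\psi$ is bounded, part 1 gives
\begin{equation}\label{green}
\int\psi\,d\Big(\pi\mu-\sum_\gamma c_\gamma\gamma^*\mu\Big)=\int\psi\kappa\,d\mu+\frac12\sum_\gamma\int_{I_\gamma}c_\gamma\,(\psi-\psi\circ\gamma)\,d(\mu-\gamma^*\mu).
\end{equation}
A harmonic measure $m$ defines such a measure by $d\mu=\bar h\,d\nu_0$. It is finite, since the collar embeds in $M$. By part 5,
\begin{equation}\label{super}
\pi\mu\ge\sum_\gamma c_\gamma\,\gamma^*\mu .
\end{equation}
Applying this to short words in both directions gives
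\begin{equation}\label{harnack}
C^{-1}\mu\le\gamma^*\mu\le C\mu\quad\text{on }I_\gamma,\text{ for short }\gamma .
\end{equation}

\section{Non-compact border leaves}\label{sec:noncompact}

\begin{propo}\label{arms}
Let $m$ be a harmonic measure and $L$ a non-compact border leaf of $U$. Then some collar of $L$ has measure zero.
\end{propo}
\begin{pf}
Suppose that every collar has positive measure. Fix $\varepsilon$ as in proposition \ref{discrete}. The set $E$ of indices with $\tau(x_i)\ge\varepsilon$ is finite by (\ref{thin}). For $i\notin E$ put $I_i=(0,\tau(x_i))$ and $H_i=\mu(I_i)$. Then $\sum H_i<\infty$. Because $U$ is saturated, holonomy maps $I_i$ onto $I_j$ whenever $i,j\notin E$ are adjacent. In that case $H_i>0$ if and only if $H_j>0$.

Infinitely many $H_i$ are positive. Otherwise a single fiber would contain points of the support of $m$ at arbitrarily small positive heights. By holonomy so would every fiber, and all $H_i$ would be positive. Removing $E$ from the adjacency graph leaves finitely many components. So there is an infinite component $A$ on which $H>0$.

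From now on let $I_i$ be empty for $i\notin A$. A word in $A$ is live on the whole of its initial fiber; put $e_\gamma=\Var(c_\gamma)$ for such a word. A word dies precisely when its last letter is the first one outside $A$, and that letter lies in $E$; put $e_\gamma=b_\gamma$ for such a word. Parts 3 and 4 of proposition \ref{discrete} give
\begin{equation}\label{summable}
\sum_\gamma|\gamma|\,e_\gamma<\infty .
\end{equation}

Choose $\beta_0>0$ smaller than some value of $H$ on $A$, and smaller than $H_i$ for all $i\in A$ adjacent to $E$. Put $\hat H=\min(H,\beta_0)$ on $A$ and $\hat H=\beta_0$ elsewhere. Define $\beta_{k+1}$ as the least value of $\hat H_i$ over the indices $i$ which are close to some $j$ with $\hat H_j\ge\beta_k$. Since $H$ tends to $0$ at infinity in $A$, the sequence $\beta_k$ is positive and decreases strictly to $0$. Put
$$g_k=\beta_k-\beta_{k+1},\qquad \psi_k=\min\big((\beta_k-\hat H)_+,\,g_k\big).$$
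Thus $\psi_k$ is a non-negative function of the index alone, and it vanishes outside $A$.

By (\ref{super}), the right side of (\ref{green}) is non-negative for $\psi=\psi_k$. We estimate its terms. Let $\Gamma_k$ be the set of live or dying words whose first and last letters have different values of $\psi_k$. Consider a live word in $\Gamma_k$ from $i$ to $j$. After reversing it if necessary, $\psi_k(i)>\psi_k(j)$. Then $H_i<\beta_k$ and $H_i<H_j$, and
$$\int c_\gamma\,d(\mu-\gamma^*\mu)\le\Var(c_\gamma)\,H_i-(\inf c_\gamma)(H_j-H_i).$$
By the definition of $\beta_{k+1}$, some short word has $\psi_k(i)-\psi_k(j)=g_k$ and $H_j-H_i\ge g_k$. Its negative contribution is at least $cg_k^2$ in size. The term $\int\psi_k\kappa\,d\mu$ is at most $g_k\beta_k$ times the sum of $b_\gamma$ over the dying words in $\Gamma_k$. Therefore
$$c\,g_k^2\le C\,g_k\beta_k\sum_{\gamma\in\Gamma_k}e_\gamma .$$

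A step between close indices changes $\psi_k$ for at most two values of $k$. Indeed, if the larger of the two values of $\hat H$ lies in $(\beta_{k+1},\beta_k]$, then the smaller is at least $\beta_{k+2}$. So a word $\gamma$ belongs to at most $200|\gamma|$ of the sets $\Gamma_k$. With (\ref{summable}), this gives
$$\sum_k\Big(1-\frac{\beta_{k+1}}{\beta_k}\Big)=\sum_k\frac{g_k}{\beta_k}<\infty .$$
This contradicts $\beta_k\to0$.
\end{pf}

\section{Compact border leaves}\label{sec:compact}

In this section $L$ is a compact lower border leaf of $U$, and $I_i=(0,\varepsilon)$ for every $i$. There are finitely many indices. We take $\varepsilon$ small enough that the plaques of all states adjacent to live ones lie in $U$. We will apply (\ref{green}) to truncations of the distribution function of $\mu$, by means of the following identity.

\begin{lem}\label{area}
Let $F$ and $G$ be bounded, continuous and non-decreasing on an interval, and let $c_*\ge0$ be continuous and of bounded variation. For $0<\lambda\le\infty$ put $Y=\min(F,\lambda)-\min(G,\lambda)$. Then
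$$\int c_*Y\,d(F-G)=\mathcal{E}(\lambda)-\tfrac12(c_*Y^2)(\mathrm{start})-\tfrac12\int Y^2\,dc_*,$$
with $\mathcal{E}(\lambda)\ge0$. If $c_*\ge c_0$ and $dG\le C_0\,dF$ with $C_0\ge1$, and if $G(t)<\lambda\le F(t)$ for some $t$, then
$$\mathcal{E}(\lambda)\ge\frac{c_0}{2C_0}\,(\lambda-G(t))^2.$$
\end{lem}
\begin{pf}
We have
$$Y\,d(F-G)=\tfrac12\,d(Y^2)+(\lambda-G)_+1_{\{F\ge\lambda\}}\,dF+(\lambda-F)_+1_{\{G\ge\lambda\}}\,dG,$$
the last two terms being absent when $\lambda=\infty$. Multiply by $c_*$ and integrate the first term by parts. Let $\mathcal{E}(\lambda)$ be $\frac12(c_*Y^2)(\mathrm{end})$ plus the integrals of the last two terms. Under the additional hypotheses,
$$\mathcal{E}(\lambda)\ge\frac{c_0}{C_0}\int_t^{\mathrm{end}}(\lambda-G)_+\,dG+\frac{c_0}2\big(\lambda-G(\mathrm{end})\big)_+^2 ,$$
which gives the lower bound.
\end{pf}

Below, $F$ is a function on states. For each word we apply the lemma on $I_\gamma$ with $G=F\circ\gamma$ and $c_*=c_\gamma$, and we write $\mathcal{E}_\gamma(\lambda)$ and $Y_\gamma$ for the resulting quantities. Put
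$$B(R)=\sum_{|\gamma|\ge R}|\gamma|^2b_\gamma ,$$
so that $B(R)\to0$ as $R\to\infty$.

\begin{propo}\label{nomass}
If $m$ is an ergodic harmonic measure, then some collar of $L$ has measure zero.
\end{propo}
\begin{pf}
Suppose not. Then $m$ is not carried by a compact leaf, so $\mu$ has no atoms. Let $F(i,t)$ be the $\mu$-measure of $I_i\cap(0,t]$. By (\ref{harnack}), $F(i,t)>0$ for all $i$ and all $t>0$.

Take $\lambda_0>0$ small, so that $F>\lambda_0$ on dead states. The states with $F<\lambda_0$ have heights that tend to $0$ with $\lambda_0$. So any word that dies at such a state has length at least $R$, where $R\to\infty$ as $\lambda_0\to0$. Let $S$ be the supremum of the differences of $\min(F,\lambda_0)$ over pairs of close states. For $\lambda\le\lambda_0$, the function $\min(F,\lambda)$ changes by at most $100|\gamma|S$ along a word $\gamma$.

Apply (\ref{green}) and (\ref{super}) to $\psi=(\lambda-F)_+$, and then use lemma \ref{area}. The starting terms vanish, since $F$ and $F\circ\gamma$ both start at $0$. We obtain
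$$\sum_\gamma\mathcal{E}_\gamma(\lambda)\le2\int\psi\kappa\,d\mu+\frac12\sum_\gamma\int Y_\gamma^2\,|dc_\gamma| .$$
The last sum is at most $C\Omega S^2$. If $\gamma$ dies at $s$, then $\psi(s)\le100|\gamma|S$, because $\psi$ vanishes on dead states. In each fiber, the set where $0<\psi\le100|\gamma|S$ has $\mu$-measure at most $100|\gamma|S$. By part 3 of proposition \ref{discrete}, $\int\psi\kappa\,d\mu\le CB(R)S^2$. Thus
$$\sum_\gamma\mathcal{E}_\gamma(\lambda)\le C\big(\Omega+B(R)\big)S^2\qquad\text{for all }\lambda\le\lambda_0 .$$

Suppose $S>0$. Choose close states $s,s'$ with $\min(F(s),\lambda_0)-F(s')\ge S/2$. Both are live when $\lambda_0$ is small. Take $\lambda=\min(F(s),\lambda_0)$. By (\ref{harnack}) and lemma \ref{area}, the short word from $s$ to $s'$ has $\mathcal{E}_\gamma(\lambda)\ge cS^2$. The constants do not depend on $\varepsilon$ or $\lambda_0$. Choosing first $\varepsilon$ and then $\lambda_0$ small gives a contradiction. So $S=0$.

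It follows that for each $\lambda<\lambda_0$, the plaques of the states with $F<\lambda$ form a saturated set. This set has positive measure, hence full measure. It lies in a collar whose height tends to $0$ with $\lambda$. The intersection of all collars is empty, so this is impossible.
\end{pf}

\begin{propo}\label{nobarrier}
There is no $u\in H(M,\F)$ which vanishes on $L$, is positive on $U$, and is non-constant on every leaf of $U$.
\end{propo}
\begin{pf}
Suppose that $u$ is such a function. Fix a small $\varepsilon$, to be specified below. Constants with a subscript may depend on $\varepsilon$. Consider the Markov chain on live states which moves from $s$ to $\gamma s$ with probability $c_\gamma(s)/\pi(s)$ and is killed with probability $\kappa(s)/\pi(s)$. We need two properties of it.

First, $u\ge c_1>0$ on the plaques of the dead states adjacent to live ones. By part 5 of proposition \ref{discrete}, the probability that the chain started at $s$ is ever killed is at most $\bar u(s)/c_1$. This is at most $1/2$ at small heights. Let $p_0$ be normalized Lebesgue measure on a compact interval of such states, and let $p_l$ be the distribution after $l$ steps. Each $p_l$ has no atoms and has mass at least $1/2$.

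Second, no leaf of $U$ stays in a thin collar of $L$. Otherwise $u$ would attain its maximum over the closure of that leaf at a point of $U$, and would be constant on the leaf through that point. Hence every state of height in $(0,\varepsilon]$ is joined by close steps to a state of height greater than $\varepsilon$. Given $t_0>0$, compactness bounds the number of steps needed from heights in $[t_0,\varepsilon]$. By part 2 of proposition \ref{discrete}, the expected number of visits to heights at least $t_0$ is therefore bounded.

For $0<\vartheta\le1/2$ define $\mu$ by $\pi\mu=\sum_{l\ge0}(1-\vartheta)^lp_l$. The symmetry of the $c_\gamma$ gives
\begin{equation}\label{resolvent}
\pi\mu=p_0+(1-\vartheta)\sum_\gamma c_\gamma\,\gamma^*\mu .
\end{equation}
In particular (\ref{harnack}) holds, uniformly in $\vartheta$. The total mass of $\mu$ is finite and at least $c/\vartheta$. Its mass above any fixed positive height is bounded independently of $\vartheta$.

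This time let $F(i,t)$ be the $\mu$-measure of $I_i\cap[t,\varepsilon)$, so that $F=0$ on dead states. We traverse the fibers downwards, so that $F$ increases. Let $S$ be the supremum of the differences of $F$ over pairs of close live states. When one state of a close pair is dead, the difference is bounded independently of $\vartheta$. So $|Y_\gamma|\le100|\gamma|(S+C_1)$ for every word and every $\lambda$.

Integrate $\psi=\min(F,\lambda)$ against (\ref{resolvent}), and use (\ref{green}) and lemma \ref{area}. Dropping the non-negative term $\int\psi\kappa\,d\mu$, we find
$$\vartheta\int\psi\,\pi\,d\mu+\frac14\sum_\gamma\mathcal{E}_\gamma(\lambda)\le\int\psi\,dp_0+\sum_\gamma(c_\gamma Y_\gamma^2)(\mathrm{start})+\sum_\gamma\int Y_\gamma^2\,|dc_\gamma| .$$
The first term on the right is bounded independently of $\vartheta$. At the starting point of $I_\gamma$, which is now its upper endpoint, some state along $\gamma$ has height $\varepsilon$. If $|\gamma|<R$, all the states along $\gamma$ then lie above a positive height depending only on $R$ and $\varepsilon$. So these words contribute at most a constant $C_R$ to the second term. Altogether, for all $\lambda\le\infty$,
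\begin{equation}\label{final}
\vartheta\int\psi\,\pi\,d\mu+\frac14\sum_\gamma\mathcal{E}_\gamma(\lambda)\le C_R+C\big(\Omega+B(R)\big)(S+C_1)^2 ,
\end{equation}
with $C_R$ and $C_1$ independent of $\vartheta$.

As in the previous proof, lemma \ref{area} gives $\sup_\lambda\sum_\gamma\mathcal{E}_\gamma(\lambda)\ge cS^2$, with $c$ independent of $\varepsilon$. Take $\varepsilon$ small and $R$ large. Then (\ref{final}) shows that $S$ is bounded independently of $\vartheta$. Now use (\ref{final}) with $\lambda=\infty$. Its right side is bounded, while its left side is at least
$$c\,\vartheta\int F\,d\mu=\frac{c\,\vartheta}2\sum_i\mu(I_i)^2\ge\frac{c_2}\vartheta .$$
Letting $\vartheta\to0$ gives a contradiction.
\end{pf}

\section{End of proof of the main theorem}

\noindent{\it Proof of theorem \ref{main}.}
Let $m$ be ergodic, and suppose that its support properly contains a minimal set $Z$. Then $m(Z)=0$, and one component $U$ of $M\setminus Z$ has full measure. Points of the support lying in $U$ accumulate on $Z$. Since $U$ has finitely many border leaves, one of them has the property that all its collars, on one side, have positive measure. This contradicts proposition \ref{arms} or proposition \ref{nomass}, and proves part 1.

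Part 2 is clear for a compact leaf. On any other measured minimal set $Z$, a transverse invariant measure has no atoms and has support $Z$. A segment whose interior meets $Z$ thus has positive measure, while short segments have uniformly small measure. So no path in $Z$ can contract. By proposition \ref{contraction}, every ergodic harmonic measure on $Z$ is totally invariant, and hence so is every harmonic measure on $Z$.

If $Z$ is unmeasured, choose an ergodic harmonic measure $m_Z$ on it and apply proposition \ref{coupling}. From every point of $Z$, almost every path is equidistributed with respect to $m_Z$. By the ergodic theorem, $Z$ carries no other ergodic harmonic measure. This proves part 3.

The open sets $\{\eta_Z>1/2\}$ are disjoint, so there are at most countably many unmeasured minimal sets. By parts 1 to 3, a harmonic measure which is not totally invariant gives positive mass to one of them. If such a measure is a limit of the empirical measures of a path, then the path comes arbitrarily close to some $Z$ at arbitrarily large times. So $\limsup\eta_Z(X_t)=1$. L\'evy's zero-one law now gives part 4.
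\hfill$\square$\\

\noindent{\it Proof of corollary \ref{minimal}.}
Equidistribution follows from uniqueness, by item 1 of section \ref{sec:background}. By theorem \ref{main}, it remains to show that two transverse invariant measures $\nu_1,\nu_2$ of a minimal foliation are proportional. Both have full support and no atoms. For small $a>0$, consider the $\nu_2$-measure of the segment that starts at $p$ and has $\nu_1$-measure $a$. As a function of $p$ it is continuous and constant on leaves, hence constant. This constant is additive and increasing in $a$, so it is linear in $a$.
\hfill$\square$\\

\noindent{\it Proof of corollary \ref{noinv}.}
By part 4 of theorem \ref{main}, $\sum_Z\eta_Z=1$. Finitely many of the open sets $\{\eta_Z>0\}$ cover $M$, and $\eta_Z$ vanishes on the other minimal sets. So the minimal sets are finite in number. Finitely many lower semicontinuous functions with sum $1$ are continuous. They are $D^t$-invariant, hence leafwise harmonic, and they are linearly independent.

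For $f\in C(M)$ put $\Pi f=\sum_jm_{Z_j}(f)\eta_{Z_j}$. The continuous function $f-\Pi f$ has integral zero for every harmonic measure. So the averages $\frac1T\int_0^TD^sf\,ds$ converge uniformly to $\Pi f$. In particular $f=\Pi f$ for $f\in H(M,\F)$.

To remove the averaging, it suffices to show that $\|D^t-D^{t+s}\|\to0$ as $t\to\infty$, uniformly for $0\le s\le1$. We use the argument of the zero-two law \cite{Fo}. The parabolic Harnack inequality \cite{LY} gives $D^2\ge cD^{2-s}$ as kernels. Hence, for a fixed small $a>0$,
$$D^2=a\,D^{2-s}\,\frac{I+D^s}2+(1-a)Q,$$
where $Q$ is a Markov operator commuting with the semigroup. The binomial coefficients give
$$\big\|2^{-k}(I+D^s)^k(I-D^s)\big\|\le C(k+1)^{-1/2}.$$
Expanding $(D^2)^l$ by the binomial theorem, we get $\|D^{2l}(I-D^s)\|\to0$, uniformly in $s$.
\hfill$\square$

\section{Leafwise harmonic functions}

\noindent{\it Proof of theorem \ref{functions}.}
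The union of the leaves on which $f$ is constant is closed. Indeed, a limit of plaques on which $f$ is constant is again such a plaque, and unique continuation extends the constancy to the leaf. This union contains every minimal set, by the maximum principle. So $U$ is a connected open saturated set different from $M$, and $f$ is constant on each of its border leaves.

The maximum of $f$ over $\overline U$ is not attained in $U$, again by the maximum principle. The border leaves are finite in number and dense in $\partial U$, so it is attained on one of them. That leaf is not compact, by proposition \ref{nobarrier} applied to $u=\max_{\overline U}f-f$. The same holds for the minimum.

By (\ref{thin}), a non-compact upper border leaf is at distance zero from some lower border leaf, on which $f$ must take the same value. The maximum and minimum of $f$ over $\overline U$ are different. We conclude that
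\begin{equation}\label{two}
U\text{ has at least two lower border leaves.}
\end{equation}

Suppose that $\F$ is $\mathbb{R}$-covered or $I$-covered. A component of the preimage of $U$ in the universal cover corresponds to an open interval of the leaf space. Every lower border leaf of $U$ has a lift corresponding to the lower endpoint of this interval. So $U$ has at most one lower border leaf, contrary to (\ref{two}). Hence no such $U$ exists, and the Liouville property holds.

It remains to prove finite dimensionality. Let $\mathcal{M}$ be the closure of the union of the minimal sets. Every function in $H(M,\F)$ is constant on each leaf of $\mathcal{M}$. Cover $M$ by finitely many closed boxes whose vertical fibers are shorter than $\delta_0$. In each box meeting $\mathcal{M}$, take the lowest and the highest plaque contained in $\mathcal{M}$. Let $L_1,\dots,L_k$ be the leaves of these plaques, and let $Z$ be the closure of their union. We show that if $f\in H(M,\F)$ vanishes on $L_1,\dots,L_k$, then it is leafwise constant. This bounds the dimension of $H/H_0$ by $k$.

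Suppose not. Take $U$ as above, and let $W$ be the component of $M\setminus Z$ containing it. Since $f$ vanishes on $\partial W$, it attains a non-zero extremum over $\overline W$ on a leaf of $W$. The closure of this leaf contains a minimal set on which $f\neq0$, and this minimal set lies in $W$. Let $L'$ be one of its leaves.

Call a maximal arc of a flow line in $W$ a {\em fiber} of $W$. By the choice of $Z$, each fiber through $L'$ is shorter than $\delta_0$. It is therefore a vertical fiber of a slab of plaques contained in $W$ and bounded by two plaques outside $W$. Every fiber of this slab meets $L'$. It follows that the union of the fibers through $L'$ is open and closed in $W$, so it equals $W$.

Thus all fibers of $W$, and hence all fibers of $U$, are shorter than $\delta_0$. Assign to each point of $U$ the leaf containing the lower endpoint of its fiber. This assignment is locally constant, and it reaches every lower border leaf of $U$. Since $U$ is connected, it has only one lower border leaf. This contradicts (\ref{two}).
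\hfill$\square$

\end{document}
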